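# Holomorphic forms on the moduli space of curves of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth of the holomorphic Euler characteristic of the moduli space of stable curves:
$$\chi(\overline{\mathcal M}_g,\mathcal O)\sim(-1)^{g-1}\gamma\,(2g)!\,g^{-7/2}(5/36)^{2g},\qquad\gamma>0 .$$
Thus $\overline{\mathcal M}_g$ carries superexponentially many independent holomorphic forms in every large genus. We deduce that the Chow group of zero-cycles on $\overline{\mathcal M}_{g,n}$ has infinite rank for all but finitely many $(g,n)$ with $g\ge1$, as speculated by Pandharipande and Schmitt.

## 1. Introduction

We work with moduli stacks over $\mathbb C$, and with rational cohomology and Chow groups. Quotient singularities are rational, so the Hodge numbers $h^{p,0}$ of these stacks equal those of any smooth projective model of their coarse spaces.

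Pikaart [Pi, Cor. 4.7] proved that the cohomology of $\overline{\mathcal M}_g$ is not of Tate type for large $g$. His classes are pushed forward from the boundary and come from the holomorphic 11-form on $\overline{\mathcal M}_{1,11}$. They vanish on $\mathcal M_g$, and so leave open the birational version of the question: *does $\overline{\mathcal M}_g$ itself carry a holomorphic form of positive degree?*

### Previous results

- The space $\overline{\mathcal M}_g$ is of general type for $g\ge22$ (Harris–Mumford, Eisenbud–Harris, Farkas–Jensen–Payne). This gives pluricanonical forms of high order, but does not give holomorphic forms.
- In a fixed positive degree there are no holomorphic forms for large $g$. They inject into $H^*(\mathcal M_g)$, which is stably tautological by Madsen–Weiss.
- Modular forms give holomorphic forms on $\overline{\mathcal M}_{1,n}$ for $n\ge11$ and on $\overline{\mathcal M}_{2,n}$ for $n\ge14$ [FP]. See [La, Pa] for recent results on low-degree cohomology.
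- Canning, Larson, Payne and Willwacher showed that $\mathcal M_g$ has polynomial point count only for $g\le8$ [CLPW]; see [PW] for marked points. These arguments detect non-Tate pieces of small weight in compactly supported cohomology.

To my knowledge, no holomorphic form of positive degree was known on $\overline{\mathcal M}_g$ for any $g$. Pandharipande and Schmitt [PS, Speculation 1.1] proposed that $CH_0(\overline{\mathcal M}_{g,n})$ has infinite rank for all but finitely many $(g,n)$ with $g\geq 1$. The cases proved at that time had $g\le2$.

### New results

**Theorem A.** *There is a constant $\gamma>0$ such that, as $g\to\infty$,*
$$\sum_p(-1)^p\,h^{p,0}(\overline{\mathcal M}_g)\ \sim\ (-1)^{g-1}\,\gamma\,\frac{(2g)!}{g^{7/2}}\Big(\frac5{36}\Big)^{2g}.$$

This is an asymptotic analogue, for the arithmetic genus, of the Harer–Zagier formula for the Euler characteristic.

**Theorem B.** *For all but finitely many $(g,n)$ with $g\ge1$:*

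1. *$\overline{\mathcal M}_{g,n}$ carries a nonzero holomorphic form of positive degree;*
2. *$CH_0(\overline{\mathcal M}_{g,n})$ has infinite rank;*
3. *the Chow ring of the open moduli space $\mathcal M_{g,n}$ has uncountable dimension.*

We prove a more general form of Theorem A. Let $K$ be the canonical bundle, $\mathbb E$ the Hodge bundle, and $\lambda=\det\mathbb E$. Fix an integer $m\ge0$, and define $\theta\in(0,1)$ and $\alpha,\rho,S$ by
$$\alpha=\frac{2m+1}{24},\qquad \theta+\theta^{-1}=2+4\alpha,\qquad \rho=2\pi^2\theta,\qquad S=\frac{4\sqrt{2\theta}\,\sin\pi\theta}{1-\theta^2}.$$
Define $s_j$ and $w_j$ by
$$\exp\Big(-\sum_{j\ge1}s_ju^j\Big)=e^{-\alpha u}\,\frac{1-e^{-u}}u=\sum_{j\ge0}w_ju^j .$$
Using the Arbarello–Cornalba $\kappa$-classes, put
$$Q=\exp\Big(\sum_{j\geq1} s_j\kappa_j\Big),\qquad Q_{g,n}=\int_{\overline{\mathcal M}_{g,n}}Q .$$

**Theorem C.** *There is a constant $\gamma_m>0$ such that, as $g\to\infty$,*
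$$\chi(\overline{\mathcal M}_g,K\otimes\lambda^m)\sim e^{-\mu}\,Q_{g,0}\sim\gamma_m\frac{(2g)!}{g^{7/2}}S^{-2g},
\qquad \mu=\sum_{j\ge1}\frac{B_j(1-\alpha)\,(8\rho)^j}{2j\,(2j)!},$$
*where $B_j$ is the Bernoulli polynomial.*

For $m=0$ we have $\theta=2/3$ and $S=36/5$, so Theorem A follows by Serre duality. For $m\ge1$, Kawamata–Viehweg vanishing turns Theorem C into an asymptotic formula for $h^0(K\otimes\lambda^m)$.

The proof determines only the parity of the degrees of the forms. In particular, it does not show that the geometric genus of $\overline{\mathcal M}_g$ is positive. I also do not compute $\gamma$ or an explicit genus bound.

### Method and credit

We expand Kawasaki's orbifold Riemann–Roch formula as a sum over graphs. Curves with nontrivial automorphisms and reducible curves turn out to contribute negligibly. Irreducible curves with $k$ nodes contribute $(-\mu)^k/k!$ times $Q_{g,0}$. These terms all have the same order of growth, but they sum to an exponential and so cannot cancel.

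The integrals $Q_{g,n}$ are the "quantum volumes" of Collier, Eberhardt, Mühlmann and Rodriguez [CEMR], at central charge $26+2m$. Their asymptotics were predicted and tested numerically there. Section 2 proves the asymptotics we need by adapting the method of Mirzakhani and Mirzakhani–Zograf [Mi, MZ]. Maloney [Ma] and Eberhardt [Eb] studied Riemann–Roch integrals on $\overline{\mathcal M}_g$ in connection with three-dimensional gravity. Organizing Kawasaki's formula by quotient curves is an idea from quantum K-theory [GT].

Throughout, $C$ denotes a constant that depends only on $m$ and may change from line to line.

## 2. The integrals $Q_{g,n}$ in large genus

For $E\ge1$, put $U(E)=E!\,E^{-3/2}S^{-E}$.

**Proposition 2.1.**

*(a) For all stable $(g,n)$ and all $d_i\ge0$,*
$$0\le\int_{\overline{\mathcal M}_{g,n}}Q\prod_i\psi_i^{d_i}\le Q_{g,n}\prod_i\frac{\rho^{d_i}}{(2d_i+1)!!}.$$
*For fixed $n$ and $d_i$, the integral is asymptotic to this upper bound as $g\to\infty$.*

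*(b) The ratio $Q_{g,0}/U(2g-2)$ has a positive finite limit. For fixed $k$, we have $Q_{g-k,2k}/Q_{g,0}\to(4\rho)^k$.*

*(c) For all stable $(g,n)$, we have $Q_{g,n}\le C^{n+1}U(2g-2+n)$.*

The proof occupies this section.

### Three recursions

For $D=(d_1,\dots,d_n)$, with $|D|=\sum d_i$, set
$$[D]_g=\rho^{3g-3+n-|D|}\prod_i(2d_i+1)!!\int_{\overline{\mathcal M}_{g,n}}Q\prod_i\psi_i^{d_i},\qquad V_{g,n}=[0^n]_g .$$
Unstable brackets and brackets with a negative entry are zero.

Let $y_j=\rho^jw_j/(2j+1)!!$ and $Y(t)=\sum y_jt^j$. We have
$$w_j=(-1)^j\frac{(\alpha+1)^{j+1}-\alpha^{j+1}}{(j+1)!},\qquad 2\alpha\rho=\pi^2(1-\theta)^2,\qquad 2(\alpha+1)\rho=\pi^2(1+\theta)^2 .$$
Therefore
$$Y(z^2)=\frac{\cos\pi(1-\theta)z-\cos\pi(1+\theta)z}{\rho z^2}=\frac{\sin\pi z}{\pi z}\cdot\frac{\sin\pi\theta z}{\pi\theta z},$$
and so
$$Y(t)=\prod_{k\ge1}(1-t/k^2)(1-\theta^2t/k^2).\tag{1}$$

Inserting $Q$ into $\psi$-integrals amounts to the shift $t_{j+1}\mapsto t_{j+1}-w_j$, for $j\ge1$, in the Witten–Kontsevich potential [KMZ]. Apply this shift to the Virasoro constraints, the dilaton equation, and the KdV equation
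$$\langle\!\langle\tau_0\tau_1\rangle\!\rangle=\tfrac1{12}\langle\!\langle\tau_0^4\rangle\!\rangle+\tfrac12\langle\!\langle\tau_0^2\rangle\!\rangle^2$$
(see [Ko, DVV]). We obtain, respectively,
$$\sum_jy_j\,[k+j,D]_g=R_g(k,D),\tag{V}$$
$$\sum_j\frac{y_j}{2j+3}\,[j+1,0^n]_g=(2g-2+n)V_{g,n},\tag{D}$$
$$4\,[1,0^{n+1}]_g=V_{g-1,n+4}+6\sum V_{g_1,|I|+2}V_{g_2,|J|+2}.\tag{K}$$
Here (D) is for stable $(g,n)$, and
$$R_g(k,D)=\sum_i(2d_i+1)[k+d_i-1,D\setminus d_i]_g+\frac12\sum_{a+b=k-2}\Big([a,b,D]_{g-1}+\sum[a,D_I]_{g_1}[b,D_J]_{g_2}\Big),$$
apart from the initial values $R_0(0,(0,0))=1$ and $R_1(1,\emptyset)=1/8$. The unlabelled sums run over $g_1+g_2=g$ and $I\sqcup J=\{1,\dots,n\}$.

### Step 1: positivity

Write $1/Y=\sum a_jt^j$ and $b(t)=(1-t)/Y=\sum b_jt^j$. By (1), the $b_j$ are nonnegative and decay exponentially. Hence $1=a_0\le a_1\le\dots\le b(1)$. Inverting (V) gives
$$[k,D]_g=\sum_ja_jR_g(k+j,D),\qquad [k,D]_g-[k+1,D]_g=\sum_jb_jR_g(k+j,D).\tag{2}$$
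Induction on $2g-2+n$ shows that $V_{g,n}>0$ and $0\le[D]_g\le V_{g,n}$ for $n\ge1$. This is the inequality in (a).

### Step 2: adding a point

Let $E=2g-2+n>0$ and $R_k=R_g(k,0^n)$, so that $R_0=0$. Define
$$\widetilde Y(t)=\int_0^1z^2Y(tz^2)\,dz,\qquad \frac{\widetilde Y}Y=\sum c_kt^k,\qquad A=\widetilde Y(1)=\frac{\sin\pi\theta}{\pi^3\theta(1-\theta^2)}.$$
Note that $S=2A\rho^{3/2}$. By (D) and (2),
$$EV_{g,n}=\sum_{k\ge0}c_kR_{k+1},\qquad V_{g,n+1}=\sum_{k\ge0}a_{k+1}R_{k+1}.\tag{3}$$

For $0\le z\le1$, the series $Y(tz^2)/Y(t)$ is a product of factors $(1-rz^2t)/(1-rt)$. Each has nonnegative coefficients, and one has $r=1$. So the $k$th coefficient of the product lies between $1-z^2$ and $a_k$. Thus $2/15\le c_k\le b(1)$. It follows that $V_{g,0}>0$ too, and that, uniformly in $(g,n)$,
$$V_{g,n+1}\asymp(2g-2+n)V_{g,n}.\tag{4}$$
From (K) we get
$$V_{g-1,n+4}\le4V_{g,n+2}.\tag{5}$$
Consequently, for fixed $h,n,n'\geq0$,
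$$V_{g-h,n'}=O(g^{n'-n-2h}V_{g,n}).\tag{6}$$

### Step 3: first limits

Fix $n$, and put $\Sigma_{g,n}=\sum V_{g_1,|I|+1}V_{g_2,|J|+1}$. We claim that $\Sigma_{g,n}=o(V_{g,n+1})$.

Write $E_1=2g_1-1+|I|$ and $E_2=2g_2-1+|J|$. By (6), the terms with $\min(E_1,E_2)\le M$ total $O_M(V_{g,n}/g)$. In the remaining terms, $E_1E_2\ge ME/2$. Add a point to both factors using (4), and apply (K). These terms then total $O(V_{g,n+2}/(Mg))=O(V_{g,n+1}/M)$. Letting $M\to\infty$ proves the claim.

For $D$ of length $n$, Step 1 and (6) give
$$R_g(k,D)=O\big((1+k+|D|)(V_{g,n}+\Sigma_{g,n})\big).$$
Now lower the entries of a bracket one step at a time, using (2). Uniformly in $D$ of length $n+1$, we get
$$V_{g,n+1}-[D]_g=O\big((1+|D|)^2(V_{g,n}+\Sigma_{g,n})\big).\tag{7}$$
This completes the proof of (a). Dominated convergence in (D) now gives
$$AV_{g,n+1}\sim2gV_{g,n}.\tag{8}$$

### Step 4: the quadratic terms are small

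Let $z_g=A^{2g}V_{g,2}/g!^2$ for $g\geq1$. By (a) and (8), equation (K) with $n=0$ becomes
$$(1+o(1))z_g=(1+o(1))z_{g-1}+\frac32\sum_{h=1}^{g-1}\binom gh^{-2}z_hz_{g-h}.\tag{9}$$
We will use the estimate
$$\sum_{1\le h\le g/2}3^h\binom gh^{-2}\le\sum_{1\le h\le g/2}(3h^2/g^2)^h=O(g^{-2}).\tag{10}$$

By induction, (9) gives $z_g\le z_1C^{g-1}$. So $\Lambda_*=\limsup z_g^{1/g}$ is finite. Suppose $\Lambda_*>1$, and choose $\Lambda$ with $\max(1,\Lambda_*/2)<\Lambda<\Lambda_*$. Then $z'_g=z_g/\Lambda^g$ is $O(2^g)$, and (9) and (10) give
$$z'_g\le(\Lambda^{-1}+o(1))\max_{h<g}z'_h .$$
Hence $z'_g$ is bounded, contradicting $\Lambda<\Lambda_*$.

So $\Lambda_*\le1$, and in particular $z_h=O((3/2)^h)$. Also, (9) implies $z_{g-h}\le2^hz_g$ for large $g$ and $h\le g/2$. By (10),
$$\sum_hV_{h,2}V_{g-h,2}=O(V_{g,2}/g^2).\tag{11}$$

By (4), each term of $\Sigma_{g,n}$ with $g_1,g_2\ge1$ is $O(g^{n-1}V_{g_1,2}V_{g_2,2})$. The other terms are covered by (6). Hence $\Sigma_{g,n}=O(V_{g,n}/g)$.

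Equations (7), (D) and (K) now give the following, for fixed $n$ and for $D$ of length $n$:
$$\frac{[D]_g}{V_{g,n}}=1+O\Big(\frac{(1+|D|)^2}g\Big),\qquad \frac{AV_{g,n+1}}{2gV_{g,n}}=1+O(g^{-1}),\qquad \frac{V_{g-1,n+2}}{V_{g,n}}=4+O(g^{-1}).\tag{12}$$
The third estimate follows first for $n=2$, and then for all $n$ from the second. It proves the second assertion of (b).

### Step 5: the power of $g$

By (12), for fixed $n\ge1$,
$$R_{k+1}=V_{g,n}\big(n+2k+O((1+k)^3/g)\big).\tag{13}$$
The function
$$H(t)=\sum_k(c_k-Aa_{k+1})t^k=\frac{\widetilde Y(t)-A/t}{Y(t)}+\frac At$$
is holomorphic in a disc of radius greater than 1. So (3) and (13) give
$$AV_{g,n+1}/V_{g,n}=2g-2+n-nH(1)-2H'(1)+O(g^{-1}).\tag{14}$$
Using $2t\widetilde Y'+3\widetilde Y=Y$ and $Y'(1)=-1/b(1)$, we find
$$H(1)=A\big(1+\tfrac12b(1)\big),\qquad H'(1)=\tfrac14+A\big(\tfrac12b'(1)-\tfrac78b(1)-1\big).$$
Thus $5H(1)+4H'(1)=1+A\beta$, where
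$$\beta=1-b(1)+2b'(1)=\sum_{j\ge1}(2j-1)b_j.$$
Applying (14) in genus $g-1$ with $n=2,3$ gives
$$A^2V_{g-1,4}=(2g-2)(2g-1)V_{g-1,2}\Big(1-\frac{1+A\beta}{2g}+O(g^{-2})\Big).$$

On the other hand, (2) and (13) give $V_{g,2}-[1,0]_g=(\beta+O(g^{-1}))V_{g,1}$. By (K), (11) and (12),
$$V_{g-1,4}=4V_{g,2}\Big(1-\frac{A\beta}{2g}+O(g^{-2})\Big).$$
Comparing the last two displays,
$$\frac{V_{g,2}}{V_{g-1,2}}=\frac{(2g-2)(2g-1)}{4A^2}\Big(1-\frac1{2g}+O(g^{-2})\Big).$$

Take the product over $g$ and use (8). For each fixed $n$, we find that $V_{g,n}$ is asymptotic to a positive multiple of $E!\,E^{-3/2}(2A)^{-E}$. Since $Q_{g,n}=\rho^{(n-3E)/2}V_{g,n}$, this proves (b).

For (c), apply (5) repeatedly to reduce to $n\le3$. This leaves $E$ unchanged and costs a factor at most $2^n$. ∎

## 3. Riemann–Roch as a sum over graphs

### Kawasaki's formula

Let $\mathcal I$ be the inertia stack of $\overline{\mathcal M}_g$. It parametrizes pairs $(X,\sigma)$, with $X$ a stable curve and $\sigma\in\operatorname{Aut}X$. For roots of unity $\zeta$, define
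$$f_1(x)=\frac x{1-e^{-x}},\qquad f_\zeta(x)=\frac{1-\zeta^{-1}}{1-\zeta^{-1}e^{-x}}\quad(\zeta\ne1).$$
These series satisfy
$$f_\zeta(0)=1,\qquad f_\zeta(x)=e^xf_{\zeta^{-1}}(-x),\qquad\prod_{\zeta^a=\eta}f_\zeta(x)=f_\eta(ax).\tag{15}$$
For a bundle $F$ with a $\sigma$-action, let $f(F)=\prod_\zeta\prod_xf_\zeta(x)$, where $x$ runs over the Chern roots of the eigenbundle $F_\zeta$. Extend $f$ multiplicatively to virtual bundles.

Let $\Omega$ be the cotangent bundle of $\overline{\mathcal M}_g$. Kawasaki's Riemann–Roch theorem [Ka] reads
$$\chi(\overline{\mathcal M}_g,K\otimes\lambda^m)=\int_{\mathcal I}c\;e^{m\lambda}f(\Omega).\tag{16}$$
The function $c$ is locally constant, equals 1 where $\sigma=1$, and satisfies
$$|c|=\prod_{\zeta\ne1}|1-\zeta|^{-\operatorname{rk}\Omega_\zeta}.\tag{17}$$

### Expanding along the boundary

Let $o$ be a $\sigma$-orbit of nodes of $X$, of length $a_o$. The conormal line of a node is the tensor product of the cotangent lines of its two branches. Let $y_o$ be its first Chern class, and let $\eta_o$ be the eigenvalue of $\sigma^{a_o}$ on it.

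If $\eta_o\ne1$, the orbit persists in every deformation of $(X,\sigma)$, and we call it *rigid*. The orbits with $\eta_o=1$ can be smoothed independently. They index the local branches of a normal crossings divisor in $\mathcal I$.

Put $\phi_\eta(u)=e^{-\alpha u}f_\eta(u)$ and
$$\varepsilon_o=\begin{cases}\phi_{\eta_o}(a_oy_o)&\text{if }\eta_o\ne1,\\[2pt] \big(1-\phi_1(a_oy_o)\big)/y_o&\text{if }\eta_o=1.\end{cases}$$
Let $\delta$ be the boundary divisor of $\overline{\mathcal M}_g$, and set
$$\Theta=e^{m\lambda-\alpha\delta}f(\Omega(\log\delta)).$$

Consider the stack of triples $(X,\sigma,N)$, where $N$ is a $\sigma$-invariant set of nodes containing all rigid orbits. Let $Z$ run over its connected components. At a general point of $Z$, the set $N$ consists of all the nodes.

**Lemma 3.1.** $\displaystyle\ \chi(\overline{\mathcal M}_g,K\otimes\lambda^m)=\sum_Zc_Z\int_Z\Theta\prod_{o\subset N}\varepsilon_o .$

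*Proof.* Let $\nu$ be the normalization of the boundary of $\overline{\mathcal M}_g$. The residue sequence gives $\Omega=\Omega(\log\delta)-\nu_*\mathcal O$. So the integrand of (16) is $c\,\Theta\cdot e^{\alpha\delta}f(-\nu_*\mathcal O)$.

Locally, $-\nu_*\mathcal O=\sum_i(\mathcal O(-D_i)-\mathcal O)$, with one boundary branch $D_i$ for each node, and $\sigma$ permutes the summands. By (15), a rigid orbit contributes the factor $\phi_{\eta_o}(a_oy_o)$ to $e^{\alpha\delta}f(-\nu_*\mathcal O)$.

For a nonrigid orbit, the $a_o$ branches all cut out the same smooth divisor in $\mathcal I$, with normal class $-y_o$. Let $\iota$ be the normalization of the resulting normal crossings divisor. By Grothendieck–Riemann–Roch, these orbits together contribute
$$\exp\Big(\iota_*\frac{\log\phi_1(a_oy_o)}{-y_o}\Big).$$
By the self-intersection formula, this is the sum, over sets of distinct local branches, of the pushforwards of $\prod_o(\phi_1(a_oy_o)-1)/(-y_o)$. Choosing such a set is the same as choosing $N$. ∎

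### The quotient graph

Let $(X,\sigma)$ be general in $Z$, and consider the nodal curve $X/\langle\sigma\rangle$. For each irreducible component $v$ of the quotient, let $X_v$ be the normalization of the part of $X$ above it. Let $d_v$ be the order of $\sigma$ on $X_v$. Then $X_v$ is a ramified, possibly disconnected, $\mathbb Z/d_v$-cover of a smooth curve of some genus $h_v$. Call $v$ *twisted* if $d_v\ge2$.

Mark two kinds of smooth points on the quotient:

- the images of nodes whose branches are exchanged by a power of $\sigma$;
- the images $b$ of smooth points of $X$ at which the cover ramifies, with index $r_b\ge2$.

Let $\Gamma$ be the dual graph of the marked quotient, with unlabelled legs. Thus $\operatorname{Aut}\Gamma$ may permute legs. Suppose $v$ has $l_v$ legs and $k_v$ other half-edges, and put
$$n_v=k_v+l_v,\qquad\bar E_v=2h_v-2+n_v,\qquad E_v=d_v\Big(\bar E_v-\sum_{b\text{ on }v}\frac1{r_b}\Big).$$
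By Riemann–Hurwitz, $-E_v$ is the Euler characteristic of $X_v$ with the preimages of the nodes removed. So $E_v$ is a positive integer, and
$$\sum_vE_v=2g-2,\qquad2h_v-2+k_v\le E_v/d_v,\qquad d_v\bar E_v\le84E_v.\tag{18}$$
The last inequality follows from $E_v/d_v\ge\bar E_v/2-1$ together with Hurwitz's bound $E_v/d_v\ge1/42$. An untwisted vertex has no legs, and has $E_v=\bar E_v$.

Put $\overline{\mathcal M}_\Gamma=\prod_v\overline{\mathcal M}_{h_v,n_v}$. Identifying the quotient graph with $\Gamma$ defines a cover $\widetilde Z$, of degree $|\operatorname{Aut}\Gamma|$, of a dense open subset of $Z$. Each component of $\widetilde Z$ is generically finite over $\overline{\mathcal M}_\Gamma$.

For each such component, choose a smooth projective variety $T$, generically finite over it, on which the covers extend to families of admissible covers. We may assume that they degenerate along a normal crossings divisor. Then $T$ maps both to $Z$ and to $\overline{\mathcal M}_\Gamma$.

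**Lemma 3.2.** *On $T$, the class $\Theta$ is the pullback from $\overline{\mathcal M}_\Gamma$ of*
$$\prod_v\exp\Big(\sum_js_jd_v^{\,j}\kappa_j^{(v)}\Big)\prod_b\frac{e^{-\alpha u_b}}{f_{\eta_b}(u_b)} .$$
*Here $u_b=d_v\psi_b/r_b^2$ for $b$ on $v$, and $\eta_b$ is a root of unity of order $r_b$.*

*Proof.* Let $\pi_v:\mathcal X_v\to T$ be the family of covers. Let $P$ be the divisor of points that are glued to form $N$, and let $R$ be the reduced divisor above the points $b$. Then $\omega_{\log}=\omega(P+R)$ is pulled back from the log dualizing sheaf of the quotient.

A nontrivial cyclic group acting faithfully on $\mathbb P^1$ has only two nonfree orbits. So the only unstable components of a fibre of $(\mathcal X_v,P)$ are rational curves with two nodes and no point of $P$. Contracting them does not change the Hodge bundle, $\pi_{v*}\omega^2(P)$, $\kappa_1$, or the cotangent lines at $P$.

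Recall that $\Omega(\log\delta)=\pi_*\omega^2$. Filter by order of pole at the nodes and along $R$. Modulo flat bundles, on which $f=1$, we obtain equivariantly
$$\Omega(\log\delta)\equiv\sum_v\pi_{v*}\omega^2(P)\equiv\sum_v\pi_{v*}\omega_{\log}^2-\sum_{x\in R}\mathbb L_x,\tag{19}$$
where $\mathbb L_x$ is the cotangent line at $x$. Above $b$ there are $d_v/r_b$ cyclically permuted lines $\mathbb L_x$, each of class $\psi_b/r_b$. By (15), the value of $f$ on their sum is $f_{\eta_b}(u_b)$.

Let $\zeta^{d_v}=1$. The $\zeta$-part of $R\pi_{v*}\omega_{\log}^s$ is the derived pushforward, from the orbifold quotient, of $\omega_{\log}^s$ tensored with a torsion line bundle. By Chiodo's formula [Ch], its $j$th Chern character is
$$\frac{B_{j+1}(s)}{(j+1)!}\,\kappa_j^{(v)}$$
plus terms from the markings and nodes that do not depend on the integer $s$. Subtracting the case $s=0$ from the case $s=2$ gives
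$$\operatorname{ch}_j(\pi_{v*}\omega_{\log}^2)_\zeta=\kappa_j^{(v)}/j!-\operatorname{ch}_j(\mathbb E_v^\vee)_\zeta\qquad(j\ge1).\tag{20}$$

By the equivariant Mumford relation [BGP], every eigenbundle of $\mathbb E_v\oplus\mathbb E_v^\vee$ has trivial rational Chern classes. Thus $f(\mathbb E_v)f(\mathbb E_v^\vee)=1$. By (15), we also have $f(\mathbb E_v)=e^{c_1(\mathbb E_v)}f(\mathbb E_v^\vee)$. Hence $\prod_vf(\mathbb E_v^\vee)=e^{-\lambda/2}$.

Since $\log f_1(u)=\sum s_ju^j-\alpha u$, equations (15), (19) and (20) give
$$f(\Omega(\log\delta))=e^{\lambda/2}\prod_v\exp\Big(\sum_js_jd_v^{\,j}\kappa_j^{(v)}-\alpha d_v\kappa_1^{(v)}\Big)\prod_bf_{\eta_b}(u_b)^{-1}.$$
Finally, Mumford's relation $\kappa_1=12\lambda-\delta$ gives
$$(m+\tfrac12)\lambda-\alpha\delta=\alpha\kappa_1=\alpha\Big(\sum_vd_v\kappa_1^{(v)}-\sum_bu_b\Big).$$
Multiplying by $e^{m\lambda-\alpha\delta}$ proves the lemma. ∎

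## 4. Proof of Theorem C

The class $y_o$ is the sum of the $\psi$-classes of two branches. Each of these is a $\psi$-class on $\overline{\mathcal M}_\Gamma$ divided by a ramification index. So, by Lemma 3.2, each component $Z'$ of $\widetilde Z$ contributes
$$\frac{\deg(Z'/\overline{\mathcal M}_\Gamma)}{|\operatorname{Aut}\Gamma|}\;c_Z\int_{\overline{\mathcal M}_\Gamma}\Theta\prod_o\varepsilon_o\tag{21}$$
to the sum in Lemma 3.1.

### The weight of one graph

**Lemma 4.1.** *Fix $\Gamma$, its set of twisted vertices, and the integers $E_v$. The absolute values of the corresponding terms (21) sum to at most*
$$\frac1{|\operatorname{Aut}\Gamma|}\prod_{v\ \mathrm{untwisted}}C^{k_v+1}U(E_v)\prod_{v\ \mathrm{twisted}}C^{E_v}\,\bar E_v!\,.$$

*Proof.* Both $n_v$ and $\dim\overline{\mathcal M}_{h_v,n_v}$ are at most $3\bar E_v$. By (18), at a twisted vertex any factor $\exp O(d_v\bar E_v)$ can be absorbed into $C^{E_v}$. We bound the three factors of (21) in turn.

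*Degrees.* The sum of the degrees is at most the number of isomorphism classes of pairs $(X,\sigma)$ over a fixed marked quotient curve. Such a pair is determined by the following choices:

- the integers $d_v\le84E_v$ at the twisted vertices;
- a $\mathbb Z/d_v$-torsor on each punctured component, for which there are at most $d_v^{2h_v+n_v}$ choices;
- the kind of each leg;
- for each edge $vw$, an equivariant identification of two orbits, for which there are at most $\min(d_v,d_w)$ choices.

The gluing above a leg of the first kind is unique, because a cyclic orbit has at most one equivariant free involution. The total is at most $\prod_{v\text{ twisted}}C^{E_v}$.

*The constant $c_Z$.* At a general point of $Z$, the representation $\Omega$ is the sum of the conormal lines of the nodes and the spaces $H^0(X_v,\omega^2(P))$.

For an orbit above an edge $vw$, the integer $a_o\operatorname{ord}(\eta_o)$ divides $d_vd_w$. Above a leg it divides $d_v$. The orbit contributes $|1-\eta_o|^{-1}$ or $1/a_o$ to (17). This is at most $d_vd_w$ for an edge, and at most $d_v$ for a leg.

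Each eigenspace of $H^0(X_v,\omega^2(P))$ lies in the space of sections of a line bundle of degree at most $2\bar E_v$ on the quotient. So it has dimension at most $3\bar E_v$. The numbers $|1-\zeta|$, for $\zeta^{d_v}=1$ and $\zeta\ne1$, are at most 2 and have product $d_v$. Any subproduct is therefore at least $2^{-d_v}$. Thus a twisted vertex contributes at most $2^{3d_v\bar E_v}$ to (17). An untwisted vertex contributes 1.

*The integral.* If $\eta$ has order $M$, then $f_\eta(u)^{\pm1}$ is bounded by an absolute constant on $|u|\le1/M$. For $\eta\neq1$, this follows from $|1-\eta|\ge4/M$.

By Cauchy's estimates, the coefficient of $\psi^i\psi'^j$ in the factor of an edge $vw$ has absolute value at most $C(2d_vd_w)^{i+j+1}$. Likewise, the coefficient of $\psi^i$ in the factor of a leg of either kind has absolute value at most $C(2d_v)^{i+1}$.

By homogeneity and Proposition 2.1(a),
$$0\le\int_{\overline{\mathcal M}_{h,n}}\exp\Big(\sum_j s_jd^j\kappa_j\Big)\prod_{t=1}^n\psi_t^{i_t}\le d^{\,3h-3+n}Q_{h,n}\prod_{t=1}^n\frac{(\rho/d)^{i_t}}{i_t!}.$$
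Sum over all exponents. Each edge costs at most $Cd_vd_we^{2\rho(d_v+d_w)}$, and each leg at most $Cd_v$. So the integral in (21) has absolute value at most
$$\prod_vd_v^{3\bar E_v}\,C^{d_vn_v}\,Q_{h_v,n_v}.$$
Now apply Proposition 2.1(c). ∎

### Summing over graphs

Put $E=2g-2$. To sum over graphs with weight $1/|\operatorname{Aut}\Gamma|$, we label the $q$ vertices, their half-edges and their legs. We then sum over perfect matchings of the half-edges, and divide by $q!\prod_v k_v!\,l_v!$.

At a twisted vertex, (18) gives $\bar E_v\le\lfloor E_v/2\rfloor+l_v$ and $h_v,l_v=O(E_v)$. Hence, for given $E_v$ and $k_v$,
$$\sum_{h_v,l_v}\frac{C^{E_v}\bar E_v!}{l_v!}\le C^{E_v}\lfloor E_v/2\rfloor!=O(U(E_v)).\tag{22}$$
So every vertex, twisted or not, has total weight at most $C^{k_v+1}U(E_v)$. It also satisfies $k_v\le E_v+2$.

**Lemma 4.2.** *Graphs with at least two vertices contribute $O(E^{-1/2}U(E))$.*

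*Proof.* Fix positive integers $E_1,\dots,E_q$ with sum $E$, and let $M=E!/\prod E_i!$. Put
$$k=\sum_i k_i,\qquad k_i'=\max(k_i-2,0),\qquad k'=\sum_i k_i'.$$
Multinomial coefficients increase with each lower entry, and $k_i'\le E_i$. Therefore $k'!\le M\prod k_i!$, and
$$k!\le(2q+k')!\le2^{4q+k'}\,q!^2\,k'!\le2^{4q+k}\,q!^2\,M\prod_ik_i!\,.$$
There are at most $\sqrt{k!}$ perfect matchings. So the contribution, summed over all $k_i$, is at most
$$4^q\sqrt M\,\prod_{i=1}^q\Big(U(E_i)\sum_{k_i\ge0}\frac{C^{k_i+1}}{\sqrt{k_i!}}\Big)\le C^q\,U(E)\,M^{-1/2}.$$
For the last step we used $\prod U(E_i)\le q^{3/2}U(E)/M$, which holds because $\prod E_i\ge E/q$.

It remains to sum over $q$ and the $E_i$. We have $\sum_{i=1}^{n-1}\binom ni^{-1/2}=O(n^{-1/2})$. By induction on $q$, this gives
$$\sum_{E_1+\dots+E_q=E}\ \prod_i\sqrt{E_i!}\le C^q\sqrt{(E-q+1)!}\,.$$
Since $E!/(E-q+1)!\ge E\,(q-2)!$, the total is at most
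$$U(E)\,E^{-1/2}\sum_{q\ge2}\frac{C^q}{\sqrt{(q-2)!}}.$$
The series converges. ∎

Graphs with a single twisted vertex contribute at most $C^E\lfloor E/2\rfloor!=o(U(E))$, by (22).

### The main term

The remaining graphs have one untwisted vertex and $k$ loops, with $0\le k\le g$. For these, $\sigma=1$ and $c_Z=1$, and the contribution is
$$J_{g,k}=\frac1{2^kk!}\int_{\overline{\mathcal M}_{g-k,2k}}Q\prod_{i=1}^k\varepsilon(\psi_{2i-1}+\psi_{2i}),$$
where
$$\varepsilon(y)=\frac{1-\phi_1(y)}y=-\sum_{j\ge1}\frac{B_j(1-\alpha)}{j!}\,y^{j-1}.$$

Proposition 2.1(a) allows us to take the large genus limit term by term, replacing each $\psi^d$ by $\rho^d/(2d+1)!!$. This replaces $(\psi+\psi')^{j-1}$ by
$$(j-1)!\,(2\rho)^{j-1}\sum_{a+b=j-1}\frac1{(2a+1)!\,(2b+1)!}=\frac{2\,(j-1)!\,(8\rho)^{j-1}}{(2j)!}.$$
Hence it replaces $\varepsilon(\psi+\psi')$ by $-\mu/(2\rho)$. By Proposition 2.1(b),
$$\lim_{g\to\infty}\frac{J_{g,k}}{Q_{g,0}}=\frac{(4\rho)^k}{2^kk!}\Big(-\frac\mu{2\rho}\Big)^k=\frac{(-\mu)^k}{k!}.$$
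Proposition 2.1 also gives $|J_{g,k}|/Q_{g,0}\le C^{k+1}/k!$, uniformly in $g$. By dominated convergence,
$$\sum_kJ_{g,k}\sim e^{-\mu}Q_{g,0}.$$
All other graphs contribute $o(U(E))=o(Q_{g,0})$. Together with Proposition 2.1(b), this proves Theorem C, and hence Theorem A. ∎

## 5. Proof of Theorem B

**(1)** By Theorem A, there is a $g_0$ such that $\overline{\mathcal M}_g$ has a nonzero holomorphic form of positive degree for all $g\ge g_0$. Forms pull back injectively under forgetful maps. So it remains to find, for each of the finitely many $g$ with $1\le g<g_0$, one value of $n$ that works.

For $g=1$, take $n=11$. Let $g\ge2$. Each forgetful map $\pi:\overline{\mathcal M}_{g,n+1}\to\overline{\mathcal M}_{g,n}$ satisfies $K=\pi^*K\otimes\omega_\pi$ and $\pi_*\omega_\pi=\mathbb E$. Therefore
$$H^0(\overline{\mathcal M}_{g,gm},K)=H^0(\overline{\mathcal M}_g,K\otimes\mathbb E^{\otimes gm})\supset H^0(\overline{\mathcal M}_g,K\otimes\lambda^m).$$
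The last space is nonzero for a suitable large $m$, because $\lambda$ is big and the generic automorphism group acts trivially on $K$.

**(2)** By the Mumford–Roitman theorem, a nonzero holomorphic form of positive degree forces $CH_0$ to have infinite rank. See [BS], and [PS, §1.2] for $\overline{\mathcal M}_{g,n}$.

**(3)** We use the standard diagonal argument [BS, To]. Suppose that $CH^*(W)$ is countable, where $W=\mathcal M_{g,n}$. Then all its classes are defined over a countable algebraically closed field $k\subset\mathbb C$.

Every finitely generated extension $F$ of $k$ embeds in $\mathbb C$ over $k$, and field extension is injective on rational Chow groups. So $CH^*(W_k)\to CH^*(W_F)$ is surjective. By localization and noetherian induction, every cycle on $W_k\times Y$, for $Y$ a $k$-variety, is rationally equivalent to a sum of exterior products.

Apply this to the diagonal in $W\times\overline{\mathcal M}_{g,n}$. It follows that the image of $H^*(\overline{\mathcal M}_{g,n})\to H^*(W)$ is spanned by algebraic classes. But the form in (1) restricts to a nonzero class of Hodge type $(p,0)$ with $p>0$. This is a contradiction. ∎

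## References

- [BGP] J. Bryan, T. Graber, R. Pandharipande, *The orbifold quantum cohomology of $\mathbb C^2/\mathbb Z_3$ and Hurwitz–Hodge integrals*, J. Algebraic Geom. 17 (2008).
- [BS] S. Bloch, V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. 105 (1983).
- [CEMR] S. Collier, L. Eberhardt, B. Mühlmann, V. Rodriguez, *The Virasoro minimal string*, arXiv:2309.10846.
- [Ch] A. Chiodo, *Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots*, Compos. Math. 144 (2008).
- [CLPW] S. Canning, H. Larson, S. Payne, T. Willwacher, *Moduli spaces of curves with polynomial point counts*, preprint, 2024.
- [DVV] R. Dijkgraaf, H. Verlinde, E. Verlinde, *Loop equations and Virasoro constraints in non-perturbative two-dimensional quantum gravity*, Nuclear Phys. B 348 (1991).
- [Eb] L. Eberhardt, *Off-shell partition functions in 3d gravity*, arXiv:2204.09789.
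- [FP] C. Faber, R. Pandharipande, *Tautological and non-tautological cohomology of the moduli space of curves*, Handbook of Moduli I (2013).
- [GT] A. Givental, V. Tonita, *The Hirzebruch–Riemann–Roch theorem in true genus-0 quantum K-theory*, arXiv:1106.3136.
- [Ka] T. Kawasaki, *The Riemann–Roch theorem for complex V-manifolds*, Osaka J. Math. 16 (1979).
- [KMZ] R. Kaufmann, Yu. Manin, D. Zagier, *Higher Weil–Petersson volumes of moduli spaces of stable $n$-pointed curves*, Comm. Math. Phys. 181 (1996).
- [Ko] M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).
- [La] H. Larson, *Chow rings, cohomology rings, and point counts of moduli spaces of curves*, arXiv:2606.29656.
- [Ma] A. Maloney, *Geometric microstates for the three dimensional black hole?*, arXiv:1508.04079.
- [Mi] M. Mirzakhani, *Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus*, arXiv:1012.2167.
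- [MZ] M. Mirzakhani, P. Zograf, *Towards large genus asymptotics of intersection numbers on moduli spaces of curves*, arXiv:1112.1151.
- [Pa] S. Payne, *On the Hodge and Tate conjectures for moduli spaces of curves*, arXiv:2605.20453.
- [Pi] M. Pikaart, *An orbifold partition of $\overline M_g^n$*, in The Moduli Space of Curves, Progr. Math. 129 (1995).
- [PS] R. Pandharipande, J. Schmitt, *Zero cycles on the moduli space of curves*, Épijournal Géom. Algébrique 4 (2020), arXiv:1905.00769.
- [PW] S. Payne, T. Willwacher, *Polynomial point counts for moduli spaces of curves with marked points*, arXiv:2609.06264.
- [To] B. Totaro, *The motive of a classifying space*, Geom. Topol. 20 (2016).
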